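# Maximal Sidon sets of cube-root size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\{1,\dots,N\}$ contains an inclusion-maximal Sidon set of size $O(N^{1/3})$. This is optimal up to the constant, removes the logarithm from Ruzsa's bound $O((N\log N)^{1/3})$, and answers a question of Erdős, Sárközy and Sós. We obtain the same optimal order in every finite cyclic group and, by an explicit construction, in $\mathbb F_2^n$.

## 1. Introduction

A subset $S$ of an abelian group is a *Sidon set* if $a+b=c+d$ with $a,b,c,d\in S$ implies $\{a,b\}=\{c,d\}$. In $\mathbb F_2^n$ we use the customary variant: no four distinct elements of $S$ sum to zero. Let $\gamma(X)$ be the least size of an inclusion-maximal Sidon subset of $X$, and write $[N]=\{1,\dots,N\}$.

If $S$ is a maximal Sidon subset of $[N]$ or $\mathbb Z/N\mathbb Z$, then every element $x$ satisfies $x\in S+S-S$ or $2x\in S+S$. Hence $N\le |S|^3+2|S|^2$, so $|S|\ge (N/3)^{1/3}$. Similarly, $\gamma(\mathbb F_2^n)\ge 2^{n/3}$.

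### Previous results

Erdős, Sárközy and Sós [4] asked whether $\gamma([N])=O(N^{1/3})$. This is Problem 156 in the collection [2]. To our knowledge, the best previous order of magnitude is that of Ruzsa [9]:
$$\gamma([N])=O\big((N\log N)^{1/3}\big).$$
Redman, Rose and Walker [7] adapted his method to show that $\gamma(\mathbb F_2^n)=O((n2^n)^{1/3})$. They suspected that the cube-root lower bound is not sharp, noting that the random greedy process also incurs the logarithmic factor, by work of Bennett and Bohman [1]. The recent general theorem of Schillewaert and Verstraëte [10] on small maximal independent sets, which they apply to Sidon-type sets in finite abelian groups, likewise carries a logarithmic factor.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for every $N\ge1$,*
$$\gamma([N])\le CN^{1/3}\qquad\text{and}\qquad \gamma(\mathbb Z/N\mathbb Z)\le CN^{1/3}.$$

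**Theorem 2.** *If $n=3k+d$ with $3\le d\le k$, then $\mathbb F_2^n$ contains a maximal Sidon set of size $2^{k+d}$. In particular, $\gamma(\mathbb F_2^n)\le 2^{10/3}\cdot2^{n/3}$ for all $n\ge18$.*

Thus $\gamma(X)=\Theta(|X|^{1/3})$ in all three settings. Our constant $C$ is very large, and we have not tried to optimize it.

### The method

Our starting point is an argument of Konyagin and Lev [6, proof of Theorem 2], based on a construction of Gabidulin, Davydov and Tombak [5]. They build an additive basis from three conics. A single conic represents a given point only if a certain obstruction in $\mathbb F_2$ vanishes. The conics are chosen so that the three obstructions sum to zero, and so they cannot all fail. Thus boundedly many *algebraically related* attempts do the work of logarithmically many independent ones.

For Theorem 2 we use this idea directly, with seven obstructions summing to zero.

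For Theorem 1 we take boundedly many parabolas in $\mathbb F_p^3$ and read their coordinates as digits of integers. The obstructions are now the carries. We give almost every target $R$ representations modulo $p$, all of whose coordinates are values of Laurent polynomials of bounded degree in one small parameter. The resulting linear relations leave only $\exp(o(R))$ possible patterns of carries, **however large $p$ is**. We then lift at random, as Ruzsa does in [9], but take the union bound over patterns instead of targets, in the manner of Vapnik and Chervonenkis. A constant $R$ therefore suffices. The last step, which bounds the completion to a maximal set by counting differences, also follows [9].

## 2. Proof of Theorem 2

Let $q=2^k$. Choose an irreducible polynomial $X^3+\alpha X+\beta$ over $\mathbb F_q$; any monic irreducible cubic takes this form after a translation. Put
$$G(x,\lambda)=x^3+\alpha x\lambda^2+\beta\lambda^3,\qquad F(x,\lambda)=(x\lambda,\,G(x,\lambda)).$$
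The form $G$ vanishes only at the origin. The map $F$ is one of Carlet's almost perfect nonlinear functions [3], but we verify what we need directly.

Let $\Lambda\subseteq\mathbb F_q$ be an $\mathbb F_2$-subspace of dimension $d$, let $V=\mathbb F_q\times\Lambda$, and set
$$S=\{(z,F(z)):z\in V\}\subseteq V\times\mathbb F_q^2\cong\mathbb F_2^n .$$
Then $|S|=2^{k+d}$. Define $B(w,w')=F(w+w')+F(w)+F(w')$. Since $F$ is quadratic over $\mathbb F_2$ and $F(0)=0$,
$$F(z)+F(z+w)+F(z+w')+F(z+w+w')=B(w,w').\tag{1}$$

**$S$ is Sidon.** By (1), it suffices to show that $B(w,w')\ne0$ for distinct nonzero $w,w'$. The first coordinate of $B(w,w')$ is $\det(w,w')$. If it vanishes, then $w'=cw$ with $c\in\mathbb F_q\setminus\{0,1\}$, and the second coordinate is $(c^2+c)G(w)\ne0$.

**$B$ maps $V\times V$ onto $\mathbb F_q^2$.** For $u,x\in\mathbb F_q$ and $\mu\in\Lambda$,
$$B\big((u,0),(ux,\mu)\big)=\big(u\mu,\ u^3(x^2+x)+\alpha u\mu^2\big).$$
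Fix a target $(b,c)$ and a three-dimensional subspace $\Lambda_0\subseteq\Lambda$. For $\lambda\in\Lambda_0\setminus\{0\}$, take $(u,\mu)=(b/\lambda,\lambda)$ if $b\ne0$, and $(u,\mu)=(1/\lambda,0)$ if $b=0$. The target is attained provided that $x^2+x=d_\lambda$, where
$$d_\lambda=\begin{cases}c\lambda^3/b^3+\alpha\lambda^4/b^2,&b\ne0,\\ c\lambda^3,&b=0.\end{cases}$$
The map $\lambda\mapsto d_\lambda$ has degree at most two over $\mathbb F_2$, so its sum over $\Lambda_0$ is zero. Since $d_0=0$, the other seven values sum to zero. They therefore cannot all lie outside the index-two subgroup $\{x^2+x:x\in\mathbb F_q\}$. This proves surjectivity.

**$S$ is maximal.** Given $(z,y)\notin S$, choose $w,w'\in V$ with $B(w,w')=y+F(z)$. By (1), the point $(z,y)$ is the sum of the three points of $S$ above $z+w$, $z+w'$ and $z+w+w'$. These points are distinct, because their sum is not in $S$. So $(z,y)$ cannot be added to $S$.

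For $n\ge18$ we can choose $d\in\{3,4,5\}$ and $k\ge5$. Then $|S|=2^{2d/3}2^{n/3}\le 2^{10/3}2^{n/3}$. ∎

The rest of the paper proves Theorem 1, with notation independent of this section.

## 3. A finite template

Nothing in this section depends on $N$.

For a *weight* $s\in\{1,2\}$, put $s'=3-s$ and define a bilinear form on triples by
$$\langle x,y\rangle=sx_1y_1+s'x_2y_2-s'x_3y_3 .$$
Let
$$\mathbf 1=(1,1,1),\qquad v^*=(0,-\tfrac14,-\tfrac14),\qquad
v=\begin{cases}(4,1,3),&s=1,\\(2,-1,3),&s=2.\end{cases}$$
In both cases, direct calculation gives
$$\langle\mathbf 1,\mathbf 1\rangle=s,\qquad \langle v,v^*\rangle=1,\qquad
\langle\mathbf 1,v\rangle=\langle\mathbf 1,v^*\rangle=\langle v,v\rangle=\langle v^*,v^*\rangle=0.\tag{2}$$
These identities will turn a quadratic equation into a linear one.

A *kind* is a pair $(s,c)$ with $s\in\{1,2\}$ and $c\in\frac1{100}\mathbb Z$, where $|c|\le2$ if $s=1$ and $|c|\le\frac94$ if $s=2$. Let $\mathcal K$ be the finite set of kinds. Put
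$$I(c)=[-1.2,\,1.2]\ \cup\ \{z\in\mathbb R:|z|\le2.9,\ cz\le0\}.$$

**Lemma 3.** *Let $(s,c)\in\mathcal K$ and $z\in I(c)$. There are a kind $(s',c')$, with $s'=3-s$, and a real number $\varepsilon$ with $|\varepsilon|\le0.49$ such that*
$$s_i\,\big|c+z/s+v_i\varepsilon-c_i\big|\le0.98\qquad(i=1,2,3),\tag{3}$$
*where $(s_1,c_1)=(s,c)$ and $(s_2,c_2)=(s_3,c_3)=(s',c')$.*

*Proof.* Put $u=c+(z+2\varepsilon)/s$. For both values of $s$, the inequalities (3) are equivalent to
$$|z+4\varepsilon|\le0.98,\qquad s'|u-c'|+2|\varepsilon|\le0.98 .$$
The second of these implies $|\varepsilon|\le0.49$. Changing the signs of $c,z,c',\varepsilon$ if necessary, we may assume that $c\ge0$ and $-2.9\le z\le1.2$.

*Case $z\le0$.* Take $\varepsilon=-z/6$. Then $|z+4\varepsilon|=2|\varepsilon|=|z|/3<0.97$, and $u=c-2|z|/(3s)\in[-2,c]$. If $u\le2$, choose $c'$ within $0.005$ of $u$. Otherwise $s=2$, and $c'=2$ gives $s'|u-c'|+2|\varepsilon|=c-2\le0.25$.

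*Case $z>0$, $s=1$.* Take $\varepsilon=-2z/5$. Then $|z+4\varepsilon|\le0.72$, $2|\varepsilon|\le0.96$ and $u=c+z/5\in[0,2.24]$. Since $s'=2$, we can choose $c'$ within $0.005$ of $u$.

*Case $z>0$, $s=2$.* Take $\varepsilon=-z/20$ and $c'=\min(c,2)$. Then $|z+4\varepsilon|\le0.96$ and $s'|u-c'|+2|\varepsilon|\le0.25+0.55z\le0.91$. ∎

**Lemma 4.** *There are an integer $m$, a Sidon set $T\subseteq\mathbb Z/m\mathbb Z$ and a map $\kappa:\mathbb Z/m\mathbb Z\to\mathcal K$ with the following properties.*

1. *$\kappa(h)=(1,0)$ for every $h\notin T$.*
2. *For every $h\in\mathbb Z/m\mathbb Z$ and every $\kappa'\in\mathcal K$, there are $t_1,t_2,t_3\in T$ with*
$$h=t_1+t_2-t_3,\qquad \kappa(t_1)=\kappa(h),\qquad \kappa(t_2)=\kappa(t_3)=\kappa'.$$

*Proof.* Let $\ell$ be a large prime and $m=\ell(\ell-1)$. Identify $\mathbb Z/m\mathbb Z$ with $\mathbb F_\ell\times\mathbb F_\ell^\times$, and take the well-known set $T=\{(x,x):x\ne0\}$ (see [8]). It is Sidon because a sum and a product determine an unordered pair.

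Let $h=(\alpha,\beta)\notin T$, so that $\alpha\ne\beta$. For $x\notin\{0,\alpha,\beta\}$, the nonzero elements
$$x_1=x,\qquad x_2=\frac{\beta(x-\alpha)}{x-\beta},\qquad x_3=\frac{x(x-\alpha)}{x-\beta}$$
satisfy $x_1+x_2-x_3=\alpha$ and $x_1x_2/x_3=\beta$. We always have $x_3\ne x_1,x_2$, while $x_1=x_2$ for at most two values of $x$. Each field element occurs at most once as $x_1$, once as $x_2$ and twice as $x_3$. Greedy selection thus gives at least $(\ell-5)/12$ pairwise disjoint triples of distinct elements of $T$ with $h=t_1+t_2-t_3$.

Choose the values of $\kappa$ on $T$ independently and uniformly, and define $\kappa$ off $T$ by property 1. The probability that property 2 fails for some $h\notin T$ is at most
$$m|\mathcal K|\big(1-|\mathcal K|^{-3}\big)^{(\ell-5)/12},$$
which is less than $1$ for large $\ell$. Fix a choice for which it does not fail. Every kind then occurs on $T$. For $h\in T$, take $t_1=h$ and take $t_2=t_3$ of kind $\kappa'$. ∎

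Fix $m$ and $T$ from now on, and let $\kappa$ be any map with properties 1 and 2. We identify residues modulo $m$ with $0,\dots,m-1$ and write $\kappa(h)=(s(h),c(h))$.

## 4. A family of Sidon sets

Let $L$ be a large multiple of $100$, to be chosen in terms of $m$ alone. Put $H=1200mL^2$, and let $p$ be any prime with
$$p\equiv-1\pmod{H!}.\tag{4}$$
Then $p>H$ and $p\equiv7\pmod 8$. By quadratic reciprocity, every prime up to $H$ is a square modulo $p$, whereas $-1$ is not. Hence
$$-1,-2,\dots,-H\ \text{ are all non-squares modulo }p.\tag{5}$$
Rational numbers with denominator prime to $p$ will also be read in $\mathbb F_p$. Set
$$M=10p,\qquad Z=mM^3L,\qquad \varphi(X_1,X_2,X_3)=X_1+MX_2+M^2X_3.$$
For $P\in\mathbb F_p^3$, let $\overline P$ be its representative in $\{0,\dots,p-1\}^3$.

A *slope* is a number $\lambda\in\frac12\mathbb Z$ with $|\lambda|\le3L$. For $t\in T$ and a slope $\lambda$, define the parabola
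$$P_{t,\lambda}(x)=s(t)\cdot\big(x,\ \lambda x,\ x^2-2m\lambda^2+t\lambda\big)\in\mathbb F_p^3\qquad(x\in\mathbb F_p).$$

A *labelling* assigns to each slope $\lambda$ a pair $(t_\lambda,\omega_\lambda)\in T\times\{0,1,2,3,4\}^3$. Given a labelling, put
$$k_\lambda=s(t_\lambda)\big(\lambda-c(t_\lambda)L\big).$$
Call $\lambda$ *active* if $k_\lambda$ is an integer and $|k_\lambda|<L$. Let $A$ be the set of integers
$$a(\lambda,x)=t_\lambda+m\,\varphi\big(\overline{P_{t_\lambda,\lambda}(x)}+p\,\omega_\lambda\big)+mM^3k_\lambda
\qquad(\lambda\text{ active},\ x\in\mathbb F_p).\tag{6}$$
The arguments of $\varphi$ in (6) lie in $[0,M/2)$. There are $12L+1$ slopes, so
$$A\subset(-Z,Z),\qquad |A|\le13Lp.\tag{7}$$

**Lemma 5.** *For every labelling, $A$ is a Sidon set.*

*Proof.* Suppose that
$$a(\lambda,x)+a(\mu',y')=a(\lambda',x')+a(\mu,y).$$
It suffices to show that $(\lambda,x)$ equals $(\lambda',x')$ or $(\mu,y)$.

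Reduce modulo $m$. Since $T$ is Sidon, after possibly exchanging the two terms on the right we have $t_\lambda=t_{\lambda'}=t$ and $t_\mu=t_{\mu'}=r$. Cancel these terms and divide by $m$. Adding two digits from $[0,M/2)$ produces no carry in base $M$, so we may compare digits. This gives
$$s(t)(\lambda-\lambda')=s(r)(\mu-\mu')=:d,$$
where $d$ is an integer with $|d|<2L$, and
$$P_{t,\lambda}(x)-P_{t,\lambda'}(x')=P_{r,\mu}(y)-P_{r,\mu'}(y').\tag{8}$$
The first coordinate of (8) says that $s(t)(x-x')=s(r)(y-y')=:u$. Put
$$\delta=\lambda+\lambda'-\mu-\mu',\qquad \xi=x+x'-y-y',\qquad g=t-r.$$
Here $\delta\in\frac12\mathbb Z$, $|\delta|\le12L$ and $|g|<m$. In particular, each of $d,\delta,g$ vanishes modulo $p$ only if it is zero.

The second and third coordinates of the left side of (8) are
$$\tfrac12\big(d(x+x')+u(\lambda+\lambda')\big)\qquad\text{and}\qquad u(x+x')-2md(\lambda+\lambda')+td,$$
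and similarly on the right. Hence, in $\mathbb F_p$,
$$d\xi+u\delta=0,\qquad u\xi=d(2m\delta-g).\tag{9}$$

*Case $d\ne0$, $\delta\ne0$.* Eliminating $\xi$ from (9) gives
$$(2\delta u/d)^2=-4\delta(2m\delta-g).$$
Since $|2m\delta|\ge m>|g|$, the integer $4\delta(2m\delta-g)$ is positive. It is at most $48L\cdot25mL=H$. This contradicts (5).

*Case $d\ne0$, $\delta=0$.* Now (9) gives $\xi=0$ and $g=0$, so $t=r$. The pairs $(\lambda,\lambda')$ and $(\mu,\mu')$ have equal sums and equal differences, and so do $(x,x')$ and $(y,y')$. Thus $(\lambda,x)=(\mu,y)$.

*Case $d=0$.* Here $\lambda=\lambda'$ and $\mu=\mu'$. If $u=0$, then $(\lambda,x)=(\lambda',x')$. Otherwise (9) gives $\delta=0$ and $\xi=0$. Then $\lambda=\mu$, and hence $t=r$ because each slope has only one label. As before, $x=y$. ∎

## 5. A labelling that covers almost everything

Every integer has a unique expression
$$n=h+m\varphi(Y)+mM^3K,\qquad 0\le h<m,\quad Y\in(\mathbb Z\cap(-3p,7p])^3,\quad K\in\mathbb Z.\tag{10}$$
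The integers with a given pair $(h,K)$ form a *cell*. The cell is *admissible* if $K/L\in I(c(h))$. There are at most $6mL$ admissible cells.

**Proposition 6.** *Let $L$ be sufficiently large in terms of $m$. For every prime $p$ satisfying (4), there are a labelling and a set $\mathcal E\subset\mathbb Z$ such that:*

1. *every integer in an admissible cell belongs to $(A+A-A)\cup\mathcal E$;*
2. *every Sidon subset of $\mathcal E$ has at most $600mLp$ elements.*

*Proof.* In Steps 1–4 we fix an admissible cell $(h,K)$. All implied constants are absolute.

### Step 1. A one-parameter family of triples of slopes

Write $(s,c)=\kappa(h)$ and put $\nu=cL+K/s$. Apply Lemma 3 with $z=K/L$ to obtain $\varepsilon$ and kinds $(s_i,c_i)$. By Lemma 4, there are $t_1,t_2,t_3\in T$ with $\kappa(t_i)=(s_i,c_i)$ and
$$t_1+t_2-t_3=h+jm,\qquad j\in\{-1,0,1\}.$$
Consider parameters $e$ satisfying
$$e\in\nu+\mathbb Z,\qquad e\ne0,\qquad |e-\varepsilon L|\le L/400,\tag{11}$$
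and put
$$\lambda_i=\lambda_i(e)=\nu+v_ie,\qquad k_i=s_i(\lambda_i-c_iL)\qquad(i=1,2,3).$$

The $k_i$ are integers. Indeed, each $c_iL$ is an integer. If $s=1$, then $\nu$ and $e$ are integers. If $s=2$, then $\lambda_1\in\frac12\mathbb Z$, while $\lambda_2=\nu-e$ and $\lambda_3=\lambda_2+4e$ are integers.

Since $s_i|v_i|\le6$, inequality (3) gives $|k_i|\le0.98L+6L/400<L$. It follows that $|\lambda_i|\le|c_i|L+L/s_i\le3L$. Thus $\lambda_i$ is a slope, and it is active whenever $t_{\lambda_i}=t_i$. Finally, by (2),
$$k_1+k_2-k_3=\langle\mathbf 1,\nu\mathbf 1+ev\rangle-scL=K.\tag{12}$$

### Step 2. Many parameters with a small common multiple

Put
$$\Delta=\big(\lfloor2\sqrt L\rfloor!\big)^2,\qquad R=\lceil L^{2/3}\rceil .$$
We claim that there is a set $E$ of $R$ parameters satisfying (11) such that $2e\mid\Delta$ for every $e\in E$, and the $3R$ slopes $\lambda_i(e)$ are all distinct.

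Condition (11) says that $f=2e$ is a nonzero integer of prescribed parity in a certain interval $J\subset[-L,L]$ of length $L/100$. For each odd $f_1\in[\sqrt L,2\sqrt L]$, there are at least $\sqrt L/400-2$ nonzero integers $f_2$ of that parity with $f_1f_2\in J$. Each satisfies $|f_2|\le\sqrt L$, so $f_1f_2\mid\Delta$.

This gives $\gg L$ pairs $(f_1,f_2)$. An integer in $[1,L]$ has $O(L^{1/4})$ divisors, so we obtain $\gg L^{3/4}$ distinct parameters $e$. The entries of $v$ are distinct and nonzero. Therefore each parameter gives three distinct slopes, and each slope arises from at most three parameters. Greedy selection proves the claim for large $L$.

### Step 3. Representations modulo $p$

For $n$ in the cell, written as in (10), put $Y'=Y-(j,0,0)\in[-3p,8p)^3$. Let $y=(y_1,y_2,y_3)$ be the reduction of $Y'$ modulo $p$, and set
$$\beta=y_2-\nu y_1\in\mathbb F_p.$$
Call $n$ *exceptional* if $\beta=0$.

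Suppose that $n$ is not exceptional. For each $e\in E$ we solve
$$P_{t_1,\lambda_1}(x_1)+P_{t_2,\lambda_2}(x_2)-P_{t_3,\lambda_3}(x_3)=y.\tag{13}$$
Write $x=(x_1,x_2,x_3)$ and $\mathbf t=(t_1,t_2,t_3)$. By (2), equation (13) is the system
$$\langle\mathbf 1,x\rangle=y_1,\qquad e\langle v,x\rangle=\beta,\qquad
\langle x,x\rangle-2ms\nu^2+\nu\langle\mathbf t,\mathbf 1\rangle+e\langle\mathbf t,v\rangle=y_3 .$$
For every $\tau\in\mathbb F_p$, the vector
$$x=\frac{y_1}{s}\,\mathbf 1+\frac\beta e\,v^*+\tau v\tag{14}$$
satisfies the first two equations and has $\langle x,x\rangle=y_1^2/s+2\tau\beta/e$. It satisfies the third when
$$\tau=\frac e{2\beta}\Big(y_3-\frac{y_1^2}{s}+2ms\nu^2-\nu\langle\mathbf t,\mathbf 1\rangle-e\langle\mathbf t,v\rangle\Big).\tag{15}$$

Let $Q_i(e)=P_{t_i,\lambda_i}(x_i)$ for this solution, and define the *carry*
$$\sigma_e(n)=\frac1p\Big(Y'-\overline{Q_1(e)}-\overline{Q_2(e)}+\overline{Q_3(e)}\Big).$$
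This is an integer vector, and it does not depend on the labelling. Its coordinates lie strictly between $-5$ and $9$, so $\sigma_e(n)\in\{-4,\dots,8\}^3$.

Suppose that, for some $e\in E$, the labelling satisfies
$$t_{\lambda_i(e)}=t_i\quad(i=1,2,3),\qquad
\omega_{\lambda_1(e)}+\omega_{\lambda_2(e)}-\omega_{\lambda_3(e)}=\sigma_e(n).\tag{16}$$
Then the three slopes are active, and (6) and (12) give
$$a(\lambda_1,x_1)+a(\lambda_2,x_2)-a(\lambda_3,x_3)=h+jm+m\varphi(Y')+mM^3K=n.$$
So $n\in A+A-A$.

### Step 4. There are few patterns of carries

Call $(\sigma_e(n))_{e\in E}$ the *pattern* of $n$. We show that the non-exceptional integers in the cell have at most
$$\exp\big(O(\sqrt L\log L)\big)\tag{17}$$
different patterns, uniformly in $p$.

Fix $n$. By (14) and (15), each $x_i$ is an $\mathbb F_p$-linear combination of $e^{-1},1,e,e^2$ with coefficients independent of $e$. Also, $\lambda_i$ is an affine function of $e$. Hence every coordinate of $Q_i(e)$ is such a combination of $e^{-2},e^{-1},\dots,e^4$. Put
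$$u(e)=\big(\Delta^2(2e)^r\big)_{r=-2}^{4},\qquad U=\Delta^2L^4 .$$
Because $2e\mid\Delta$, we have $u(e)\in\mathbb Z^7$, and its entries have absolute value at most $U$. These vectors do not depend on $n$.

Since $p\nmid2\Delta$, every coordinate of $Q_i(e)$ has the form $u(e)\cdot b \bmod p$, with $b\in\{0,\dots,p-1\}^7$ independent of $e$. The corresponding coordinate of $\overline{Q_i(e)}/p$ is the fractional part $\{u(e)\cdot b/p\}$. Consequently, any one coordinate of $\sigma_e(n)$ can be written, simultaneously for all $e\in E$, as
$$\eta-\{u(e)\cdot\theta_1\}-\{u(e)\cdot\theta_2\}+\{u(e)\cdot\theta_3\},\tag{18}$$
where $\eta\in[-3,8)$ and $\theta_1,\theta_2,\theta_3\in[0,1)^7$ depend on $n$ but not on $e$.

Record the following data:

- the half-open grid cube of side $1/(22U)$ containing $(\eta,\theta_1,\theta_2,\theta_3)\in\mathbb R^{22}$;
- the integers $\lfloor u(e)\cdot\theta_i\rfloor$, for all $e\in E$ and $i=1,2,3$.

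If two integers $n$ give the same data, their values of (18) differ by less than $(1+21U)/(22U)\le1$ for every $e$. These values are integers, so they are equal.

There are $11(22U)^{22}$ possible cubes. For fixed $i$, the integer parts are determined by which of the half-spaces
$$\{\theta\in\mathbb R^7:u(e)\cdot\theta\ge k\}\qquad(e\in E,\ k\in\mathbb Z,\ |k|\le7U)$$
contain $\theta_i$. There are at most $15RU$ of these. Any $w$ closed half-spaces in $\mathbb R^7$ give at most $\sum_{r\le7}\binom wr\le(w+1)^7$ membership patterns. Indeed, after a slight enlargement of the half-spaces, each pattern occurs on an open region of a hyperplane arrangement, and the standard bound on the number of regions applies.

Taking all three coordinates into account, the number of patterns is at most
$$\big(11(22U)^{22}(16RU)^{21}\big)^3.$$
Since $\log U=O(\sqrt L\log L)$, this proves (17).

### Step 5. Choosing the labelling

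Make the choices in Steps 1 and 2 for every admissible cell. Then label the slopes independently and uniformly at random.

Fix a cell and one of its patterns. Every element of $\{-4,\dots,8\}$ has the form $\omega+\omega'-\omega''$ with $\omega,\omega',\omega''\in\{0,\dots,4\}$. So for each $e\in E$, the event (16) has probability at least $\rho=(125m)^{-3}$. These $R$ events depend on $n$ only through its pattern. They are independent, because they involve disjoint sets of slopes. The probability that they all fail is therefore at most $\exp(-\rho R)$.

By (17), the probability that this happens for some admissible cell and some pattern is at most
$$6mL\exp\big(O(\sqrt L\log L)-\rho L^{2/3}\big).$$
This is less than $1$ once $L$ is large in terms of $m$. Let $\mathcal E$ be the set of exceptional integers in admissible cells. Assertion 1 then holds for some labelling.

### Step 6. The exceptional integers

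Two exceptional integers in the same cell differ by $m\varphi(W)$, where $W\in\mathbb Z^3$ satisfies $|W_i|<10p$ and $W_2\equiv\nu W_1\pmod p$. There are at most $20p\cdot20\cdot20p=8000p^2$ such vectors.

A Sidon set of size $r$ has $r(r-1)$ distinct nonzero differences. It therefore contains at most $100p$ exceptional integers from each cell. Summing over at most $6mL$ cells proves assertion 2. ∎

## 6. Proof of Theorem 1

Fix $L$ as in Proposition 6. Now $m$, $L$ and $H$ are absolute constants. It suffices to treat large $N$.

By the prime number theorem for arithmetic progressions, the ratio of consecutive primes satisfying (4) tends to $1$. Since $Z=1000mLp^3$, for large $N$ we can choose such a prime $p$ with $N/Z$ in any fixed interval of positive reals having positive length. Then $p=O(N^{1/3})$.

In (10) we have $|h+m\varphi(Y)|<mM^3$, so $|n/Z-K/L|<1/L\le0.01$. Hence an integer $n\equiv h\pmod m$ lies in an admissible cell whenever
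$$|n|\le1.19Z,\qquad\text{or}\qquad |n|\le2.89Z\ \text{ and }\ c(h)\,n\le0.\tag{19}$$

We also use the following observation. If $A\subseteq S$ and $S$ is Sidon, then
$$(S\setminus A)\cap(A+A-A)=\varnothing.\tag{20}$$
Indeed, $x+a_3=a_1+a_2$ with $x\in S$ and $a_i\in A$ forces $x\in\{a_1,a_2\}$.

**Intervals.** Choose $p$ with $2.1Z\le N\le2.2Z$, and take $A$ and $\mathcal E$ from Proposition 6. The interval $X=[N]-\lfloor N/2\rfloor$ contains $A$ by (7), and it lies in $[-1.19Z,1.19Z]$.

By Lemma 5, we can extend $A$ to a maximal Sidon subset $S$ of $X$. By (19), (20) and Proposition 6, the set $S\setminus A$ is a Sidon subset of $\mathcal E$. Thus
$$|S|\le13Lp+600mLp=O(N^{1/3}).$$
Translating $S$ gives the required maximal Sidon subset of $[N]$.

**Cyclic groups.** Since $T$ is Sidon, there is at most one ordered pair $(t,t')$ of distinct elements of $T$ with $t-t'\equiv N\pmod m$. If this pair exists and $c(t)>0>c(t')$, replace $c(h)$ by $-c(h)$ for every $h$. This preserves both properties in Lemma 4, and it does not affect $L$, which depends only on $m$. Since $c$ vanishes off $T$, we may therefore assume that
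$$\text{no residues } h,h' \text{ satisfy both } h-h'\equiv N \pmod m\ \text{ and }\ c(h)>0>c(h').\tag{21}$$

Choose $p$ with $4Z\le N\le4.05Z$, and take $A$ and $\mathcal E$ from Proposition 6. By (7), $A+A-A-A\subset(-N,N)$. So the image $A'$ of $A$ in $\mathbb Z/N\mathbb Z$ is a Sidon set.

Every residue modulo $N$ has a representative in an admissible cell. To see this, let $0\le n<N$. If $n$ or $n-N$ has absolute value at most $1.19Z$, use (19). Otherwise both have absolute value at most $2.86Z$, and by (21) one of them satisfies the second condition in (19).

Extend $A'$ to a maximal Sidon set $S\subseteq\mathbb Z/N\mathbb Z$. For each element of $S\setminus A'$, choose a representative in an admissible cell. These representatives form a Sidon set of integers. By (20), applied to $A'$, none of them belongs to $A+A-A$, so they all belong to $\mathcal E$. Once again,
$$|S|\le13Lp+600mLp=O(N^{1/3}).$$
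This completes the proof. ∎
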